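\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\p{\partial}
\def\S{\Sigma}
\DeclareMathOperator\Int{Int}
\DeclareMathOperator\Inv{Inv}
\DeclareMathOperator\Wh{Wh}

\title[The converse of the continuation theorem]{Half-handles and the converse of Conley's continuation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Conley's question of how far the index of an isolated invariant set determines its continuation class. For every $n\geqslant 3$ we construct an isolated invariant set in $\R^n$ which cannot be continued to the empty set, although its forward and backward indices are both contractible. The obstruction comes from factorizations of groups. We prove that for $n\geqslant 6$ a set in $\R^n$ continues to the empty set if and only if this obstruction and the homological index vanish. The proof simplifies the exit set by moves which resemble half-handles. As an application of the same moves, we show that after stabilization the continuation class is determined exactly by the simple homotopy type of the index.
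\end{abstract}
\maketitle

\section{Introduction}

The Conley index \cite{Co} is one of the main topological tools for finding invariant sets of flows. It assigns a pointed homotopy type $h(S)$ to an isolated invariant set $S$. Its usefulness rests on the continuation theorem, by which $h(S)$ does not change under deformations of the flow that keep the set isolated. In particular, a set with non-trivial index cannot be made to disappear. Conley asked about the converse: to what extent does the index determine the continuation class \cite[p.~83]{Co}? The basic case is whether a set with trivial index can be continued to the empty set. Reversing time gives a second invariant $h^*(S)$, so one should assume that both are trivial.

Reineck showed that every isolated invariant set of a smooth flow continues to an invariant set of a gradient flow \cite{Re1}. He also reduced the number of rest points to the minimum, under simple connectivity hypotheses on an isolating block \cite{Re2}. Such hypotheses are not preserved by continuation. More recently the question was taken up for asymptotically stable equilibria by Jongeneel and Schwan \cite{JS} and by Kvalheim \cite{Kv}. Knotted attracting orbits in $\R^3$ show that the index is not a complete invariant in general, but they say nothing about the basic case.

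In this paper we answer the basic case in the negative in every dimension $n\geqslant3$, and for $n\geqslant 6$ we determine exactly what the index misses. We introduce a new invariant of continuation, which consists of flat bundles whose structure group is a product of three subgroups. With its help we find a gradient flow on $\R^n$ and an invariant set with four rest points, such that both indices are contractible and the set cannot be removed; see Theorem~\ref{thm:example}. It follows that the indices of \emph{any} isolated invariant set in $\R^n$ are shared by infinitely many continuation classes. Our main result, Theorem~\ref{thm:main}, says that for $n\geqslant 6$ there is no further obstruction: a set in $\R^n$ continues to the empty set if and only if the new invariant and the homological index are trivial. In a general manifold one has to add a Whitehead torsion. Theorem~\ref{thm:minimal} gives a similar criterion for continuation to a hyperbolic rest point of index $2,\dots,n-2$.

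We also answer Conley's question completely after stabilization. Once enough contracting directions have been added to the flow, continuation classes correspond bijectively to simple homotopy types of finite pointed complexes; see Theorem~\ref{thm:stable}. We do not classify all continuation classes in a fixed dimension, a problem which contains knot theory. We also do not know whether the criterion of Theorem~\ref{thm:main} is sufficient for $n=3,4,5$.

Our moves resemble the half-handles of Borodzik, N\'emethi and Ranicki \cite{BNR}. They observed that an interior handle of a cobordism of manifolds with boundary can be brought to the boundary and split into two half-handles. An isolating block is such a cobordism, and we should like to simplify its two ends by surgery. A continuation offers no way of doing surgery in their interior. It does allow each of the two halves of a surgery, provided that the half is performed along the whole length of the flow lines. Our invariant measures the failure of these operations to simplify the fundamental groups.

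Several other ingredients have precedents. The comparison of two blocks uses the shaving and squeezing of \cite{CE,Co}. In dimension three, the removal of a product region is a product decomposition in the sense of Gabai \cite{Ga}. Counting flat bundles with boundary conditions is an idea from Dijkgraaf--Witten theory \cite{DW}, and our count is close in spirit to Kuperberg's invariant \cite{Ku} and its sutured version \cite{LN}.

Here is an outline. Section~\ref{ss:notes} collects what we need about blocks. In Section~\ref{S:half} we translate continuation into moves on blocks and define the invariant. The main theorem is proved in Section~\ref{S:empty}, and the stable classification in Section~\ref{S:stable}. The examples are in Section~\ref{S:non}, which depends only on Section~\ref{S:half}.

\subsection{Notes on isolating blocks}\label{ss:notes}

Throughout, $M$ is a connected smooth $n$-manifold without boundary, vector fields are smooth, and $I=[0,1]$. For a vector field $X$ and a compact set $N\subset M$, let $\Inv(N,X)$ be the union of the complete orbits contained in $N$. If it lies in $\Int N$, then $N$ is an \emph{isolating neighbourhood} and $S=\Inv(N,X)$ is an \emph{isolated invariant set}. The field $X$ is regarded as a part of the datum $S$.

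\begin{definition}
Suppose that $N$ is an isolating neighbourhood for each member of a continuous path of vector fields $X_t$, $t\in I$. Then $\Inv(N,X_0)$ is said to \emph{continue} to $\Inv(N,X_1)$. \emph{Continuation} is the equivalence relation generated in this way.
\end{definition}

\begin{definition}
A \emph{block} is a compact $n$-dimensional submanifold with corners $N\subset M$, whose boundary is the union of two faces $N^-$ and $N^+$ meeting along the corner $B$. Any of these sets may be empty. A vector field is \emph{adapted} to $N$ if it points strictly outwards along the \emph{exit face} $N^-$ and strictly inwards along the \emph{entrance face} $N^+$. We write $C$ for the closure of $M\setminus N$.
\end{definition}

The fields adapted to $N$ form a non-empty convex set which is $C^0$-open, and $N$ is an isolating neighbourhood for each of them. Hence a block determines a continuation class. Conversely, every neighbourhood of an isolated invariant set $S$ contains a block $N$ to which the given field is adapted and which isolates $S$; see \cite{CE,WY}. The forward and the backward index and the homological index are
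\[h(S)=N/N^-,\qquad h^*(S)=N/N^+,\qquad CH_*(S)=H_*(N,N^-;\Z).\]

\begin{remark}\label{rem:side}
Orbits which enter $N$ close to $B$ leave it after a short time. Removing these orbits turns $N$ into a cobordism between two manifolds with boundary, $N^+$ and $N^-$. This cobordism has a \emph{side} $B\times I$, whose vertical segments $\{b\}\times I$ are pieces of orbits. Tapering the side gives back a block with a corner. Neither operation changes the invariant set, and we use the two forms interchangeably. In either form, a block is determined up to isotopy by the submanifold $N$, with corners rounded, and the submanifold $N^-\subset\p N$.
\end{remark}

\section{Half-handles and continuation}\label{S:half}

\subsection{Product enlargements}

\begin{definition}
A block $N_1$ is a \emph{product enlargement} of a block $N_0$ if
\[N_1=N_0\cup(\S\times I),\qquad N_1^+=N_0^+\cup(\S\times\{0\}),\qquad N_1^-=N_0^-\cup(\S\times\{1\}).\]
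Here $\S$ is a compact $(n-1)$-manifold, and $\S\times I$ meets $N_0$ in a subset $\p_0\S\times I$ of the side, where $\p_0\S\subset\p\S$ has codimension zero. Two blocks are \emph{equivalent} if they are connected by a finite sequence of ambient isotopies, product enlargements and their inverses.
\end{definition}

\begin{proposition}\label{prop:moves}
Two blocks determine the same continuation class if and only if they are equivalent.
\end{proposition}

\begin{proof}
An ambient isotopy carries an adapted field along, and this is a continuation. For a product enlargement, extend a field on $N_0$ by the vertical field on $\S\times I$. The two blocks then isolate the same set.

Conversely, let $N$ be an isolating neighbourhood for a path $X_t$, and choose a block $N'\subset\Int N$ for $\Inv(N,X_{t_0})$. For $t$ close to $t_0$ the field $X_t$ is adapted to $N'$, and $\Inv(N',X_t)=\Inv(N,X_t)$. So it is enough to show that two blocks $N_1,N_2$ for the same field and the same set $S$ are equivalent.

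Fix a large $T$. The points of $N_1^+$ whose forward orbits never leave $N_1$ form a compact subset of $\Int N_1^+$. Choose a compact codimension zero neighbourhood of this subset, so small that orbits starting in it stay in $N_1$ for a time longer than $2T$. Delete from $N_1$ the orbits which enter outside this neighbourhood. From each remaining orbit segment cut off the first $T$ units of time after its entrance and the last $T$ units before its exit. We obtain a block $N_0$ for $S$, which is equivalent to $N_1$ by construction. Each orbit segment in $N_1$ meets it in a connected set. As $T$ grows, $N_0$ shrinks to $S$, so we may assume that $N_0\subset\Int N_2$.

For large $T$, every orbit segment in $N_2$ with both ends in $N_0$ lies in $N_1$, and hence in $N_0$. Otherwise, letting $T\to\infty$, we would find a point outside $\Int N_1$ whose whole orbit lies in $N_2$. Thus an orbit which leaves $N_0$ does not return to it within $N_2$. It cannot stay in $N_2$ for ever, because it would then approach $S$. So the flow carries $N_0^-$ into $N_2^-$, and the backward flow carries $N_0^+$ into $N_2^+$. Stretch $N_0$ accordingly. The rest of $N_2$ consists of orbit segments running from $N_2^+$ to $N_2^-$, so $N_2$ is a product enlargement of the stretched block.
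\end{proof}

In a product enlargement, $N_1$ collapses to $N_0\cup N_1^-$. This gives the following.

\begin{corollary}\label{cor:simple}
The simple homotopy type of $N/N^-$ is invariant under continuation. So is the simple homotopy type of the based chain complex $C_*(N,N^-;\Z\pi)$, where $\pi=\pi_1(M)$.
\end{corollary}

\subsection{Half-handle moves}

In \cite[Sections~2 and~3]{BNR} a handle of index $k$ is split into a left and a right half-handle. The left one removes a neighbourhood of a properly embedded $(k-1)$-disk from a level set, and the right one attaches a $k$-handle to the boundary of that level set. The moves below act similarly on all the levels of a block at once.

\begin{lemma}\label{lem:half}
Each of the following operations replaces $N$ by an equivalent block.
\begin{itemize}
\item[(L)] \emph{The left move of index $k$.} Let $D^{k-1}\times I$ be neatly embedded in $N$, with its two ends in $N^+$ and $N^-$, and with $\p D^{k-1}\times I$ a union of vertical segments of the side. Remove a tubular neighbourhood of it.
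\item[(R)] \emph{The right move of index $k$, where $2k<n$.} Let $D^k$ be neatly embedded in $C$, with $\p D^k\subset B\times\{1/2\}$. Add a tubular neighbourhood of it, in such a way that each of $N$, $N^-$ and $N^+$ acquires a $k$-handle attached along $\p D^k$.
\end{itemize}
\end{lemma}

\begin{proof}
In (L), trivialize the normal bundle over $D^{k-1}\times\{0\}$. Extend the trivialization constantly along the vertical segments of $\p D^{k-1}\times I$, and then over $D^{k-1}\times I$. The tubular neighbourhood takes the form $(D^{k-1}\times D^{n-k})\times I$, so $N$ is a product enlargement of the new block.

In (R), the vertical direction is a non-vanishing normal field of $D^k$ along $\p D^k$. It extends over $D^k$, because $\pi_{k-1}(S^{n-k-1})=0$. Taking the side to be thin, we obtain a neighbourhood $(D^k\times D^{n-1-k})\times I$ attached to the side. This is a product enlargement.
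\end{proof}

We call a block \emph{fully connected} if $B$, $N^-$, $N^+$, $N$ and $C$ are all non-empty and connected. With a base point in $B$, we denote their fundamental groups by $\pi_B$, $\pi_-$, $\pi_+$, $\pi_N$ and $\pi_C$. The inclusions give homomorphisms
\begin{equation}\label{eq:diagram}
\pi_B\longrightarrow\pi_\pm,\qquad \pi_\pm\longrightarrow\pi_N,\qquad \pi_\pm\longrightarrow\pi_C .
\end{equation}
The two composites $\pi_B\to\pi_N$ agree, and so do the two composites $\pi_B\to\pi_C$. We often use the same letter for an element and its images.

\begin{lemma}\label{lem:groups}
Let $n\geqslant 6$ and let $N$ be fully connected. Each of the following changes of the diagram \eqref{eq:diagram} is realized by an equivalent fully connected block. In each case the old diagram maps naturally to the new one, and the groups not mentioned stay the same.
\begin{itemize}
\item[(M1)] Given $c\in\pi_C$, add one common free generator to $\pi_B$, $\pi_\pm$ and $\pi_N$, which maps to $c$.
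\item[(M2)] Given $a_\pm\in\pi_\pm$ with the same image in $\pi_N$, add a free generator to $\pi_B$ which maps to $a_-$ and to $a_+$, and impose the relation $a_-=a_+$ in $\pi_C$.
\item[(M3)] Given $b\in\pi_B$ which is trivial in $\pi_C$, impose the relation $b=1$ in $\pi_B$, $\pi_\pm$ and $\pi_N$.
\item[(M4)] Given $g\in\pi_N$, add a free generator $x_-$ to $\pi_-$ and to $\pi_N$, add a free generator $x_+$ to $\pi_+$ whose image in $\pi_N$ is $x_-g$, and add a free generator to $\pi_C$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\dim B\geqslant4$. The disks removed below have codimension at least three, so their removal does not affect fundamental groups.

For (M1), make a right move of index $1$ along an arc in $C$ which represents $c$ and has both ends near the base point. The manifold $B$ undergoes a surgery on $S^0$.

For (M2), represent $a_\pm$ by arcs in $N^\pm$ with ends near the base point. Together with two vertical segments they form a loop which is null-homotopic in $N$. By general position this loop bounds an embedded square. Make a left move of index $2$ along the square. Again $B$ undergoes a surgery on $S^0$, and its new loop runs parallel to both arcs. A $2$-handle is attached to $C$ along the boundary of the square.

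For (M3), represent $b$ by an embedded circle in $B$. It bounds an embedded disk in $C$, along which we make a right move of index $2$. The manifold $B$ undergoes a surgery on this circle.

For (M4), choose an arc in $N$ from $N^-$ to $N^+$ which represents $g$ and has both ends near the base point. A left move of index $1$ along it punctures both faces, adds a sphere $S^{n-2}$ to $B$, and attaches a $1$-handle to $C$. Join the sphere to the old part of $B$ by a right move of index $1$. Let $x_\pm$ be the loop which runs along the new handle to the sphere, and returns to the base point by a short path in $N^\pm$. Then $x_-^{-1}x_+=g$ in $\pi_N$.
\end{proof}

Thus (M4) consists of the two halves of a surgery of index $1$, while (M2) and (M3) are the two halves of a surgery of index $2$.

\subsection{Triangular groups}\label{ss:tri}

\begin{definition}
A \emph{triangular group} is a discrete group $G$ with subgroups $U^-$, $H$, $U^+$, such that $H$ normalizes $U^-$ and $U^+$, and the multiplication map $U^-\times H\times U^+\to G$ is a bijection. We put $G^\pm=HU^\pm$.
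\end{definition}

The definition implies that
\begin{equation}\label{eq:tri}
G^-G^+=G,\qquad G^-\cap G^+=H,\qquad G^\pm/U^\pm=H.
\end{equation}
Consequently, in a set on which $G$ acts freely and transitively, any $G^-$-orbit meets any $G^+$-orbit in exactly one $H$-orbit.

\begin{example}\label{ex:A5}
Let $G=A_5$ and $H=1$. Let $U^-=A_4$ be the stabilizer of $5$, and let $U^+$ be generated by $(1\,2\,3\,4\,5)$. The two subgroups have coprime orders $12$ and $5$, so $G$ is triangular.
\end{example}

\begin{definition}\label{def:structure}
A \emph{$G$-structure} on a block $N$ consists of
\begin{itemize}
\item a principal $G$-bundle $E$ over $N$, with reductions $E^\pm\subset E|_{N^\pm}$ to $G^\pm$;
\item a principal $H$-bundle $F$ over $C$;
\item isomorphisms $E^\pm/U^\pm\cong F|_{N^\pm}$, which over $B$ induce the same isomorphism from the $H$-bundle $E^-\cap E^+$ to $F|_B$.
\end{itemize}
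A principal $H$-bundle $F$ over the whole of $M$ defines a structure with $E=F\times_HG$ and $E^\pm=F\times_HG^\pm$. Structures isomorphic to one of these are called \emph{induced}.
\end{definition}

If $H=1$, a structure is just a $G$-bundle with two reductions, and it does not involve the ambient manifold. Every structure on the empty block is induced.

\begin{proposition}\label{prop:invariant}
An equivalence of blocks gives a bijection between their sets of isomorphism classes of $G$-structures. This bijection preserves the induced structures.
\end{proposition}

\begin{proof}
It suffices to consider a product enlargement $N_1=N_0\cup(\S\times I)$. For the complements we have $C_0=C_1\cup(\S\times I)$. When a block is viewed as a cobordism, we transport $E^-$ and $E^+$ along the vertical segments of the side. The last condition of Definition~\ref{def:structure} then identifies their intersection with $F$ over the side.

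Take a structure on $N_1$, and transport $E^\pm$ vertically over $\S\times I$. By \eqref{eq:tri} their intersection is a principal $H$-bundle $E^0$ over $\S\times I$, and
\begin{equation}\label{eq:E0}
E=E^0\times_HG,\qquad E^\pm=E^0\times_HG^\pm\qquad\text{over }\S\times I.
\end{equation}
The given isomorphisms identify $E^0$ with $F$ over $(\S\times I)\cap C_1$. Gluing $E^0$ to $F$ gives an $H$-bundle over $C_0$. Together with the restrictions of $E$ and $E^\pm$, it forms a structure on $N_0$.

Conversely, take a structure on $N_0$. Put $E^0=F|_{\S\times I}$ and define $E$ and $E^\pm$ over $\S\times I$ by \eqref{eq:E0}. They glue to the given bundles along $\p_0\S\times I$. The two constructions are mutually inverse, and both take induced structures to induced ones.
\end{proof}

We can therefore speak of the $G$-structures on an isolated invariant set. For a fully connected block they are described by monodromy, as follows.

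\begin{lemma}\label{lem:monodromy}
Let $N$ be fully connected. Suppose that homomorphisms
\[\pi_N\to G,\qquad \pi_\pm\to G^\pm,\qquad\pi_C\to H\]
commute with the maps \eqref{eq:diagram}, the inclusions $G^\pm\subset G$ and the projections $G^\pm\to H$. Then they define a $G$-structure, and every structure arises in this way. If the structure is induced, then the images of $\pi_N$ and $\pi_\pm$ lie in $H$.
\end{lemma}

\begin{proof}
Choose a point of $E^-\cap E^+$ over the base point. It identifies the fibres of $E$, $E^\pm$ and $F$ with $G$, $G^\pm$ and $H$, and the first assertion is the usual correspondence between bundles and their monodromies. In an induced structure, $E$ has a reduction to $H$ over the whole of $N$, whose fibre over the base point is $G^-\cap G^+=H$. The monodromy preserves this fibre.
\end{proof}

\section{Continuation to the empty set}\label{S:empty}

We consider the following condition on an isolated invariant set $S$:
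\begin{equation}\label{eq:cond}
\textit{for every triangular group $G$, every $G$-structure on $S$ is induced.}
\end{equation}
By Proposition~\ref{prop:invariant} it depends only on the continuation class. By Lemma~\ref{lem:monodromy} it is a condition on fundamental groups.

\begin{theorem}\label{thm:main}
Let $n\geqslant6$, and suppose that $\pi=\pi_1(M)$ is finitely presented. An isolated invariant set $S\subset M$ with block $N$ continues to the empty set if and only if
\begin{itemize}
\item $S$ satisfies \eqref{eq:cond}, and
\item the complex $C_*(N,N^-;\Z\pi)$ is acyclic and has zero torsion in $\Wh(\pi)$.
\end{itemize}
In particular, $S\subset\R^n$ continues to the empty set if and only if it satisfies \eqref{eq:cond} and $CH_*(S)=0$.
\end{theorem}

Let $b_k$ be the rank of $CH_k(S)$, and let $t_k$ be the least number of generators of its torsion subgroup.

\begin{theorem}\label{thm:minimal}
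Let $n\geqslant6$ and let $M$ be simply connected.
\begin{itemize}
\item[(a)] Suppose that $S$ satisfies \eqref{eq:cond} and $CH_0(S)=CH_n(S)=0$. Then $S$ continues to an invariant set of a gradient flow whose rest points are hyperbolic, with exactly $b_k+t_k+t_{k-1}$ of them of index $k$.
\item[(b)] Let $2\leqslant k\leqslant n-2$. Then $S$ continues to a hyperbolic rest point of index $k$ if and only if it satisfies \eqref{eq:cond} and $CH_*(S)$ is a single copy of $\Z$ in degree $k$.
\end{itemize}
\end{theorem}

The numbers in (a) are the smallest ones allowed by the Morse inequalities. The proofs take up Sections~\ref{ss:about}--\ref{ss:revisited}.

\subsection{About the proof}\label{ss:about}

We want to apply the $s$-cobordism theorem to a block, and for this its fundamental groups have to be simplified. Each of the moves (M1)--(M4) removes one defect of the diagram \eqref{eq:diagram}, but it may create new ones. So we make all possible moves, infinitely many of them. In the limit the diagram turns into a triangular group, which comes with a structure on the original block. Condition \eqref{eq:cond} says that this structure is induced. This information is already visible after finitely many moves, and then finitely many further moves complete the simplification. The outcome is the following statement.

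\begin{proposition}\label{prop:simplify}
Let $n\geqslant6$ and let $\pi$ be finitely presented. Suppose that a block $N$ satisfies \eqref{eq:cond} and that each component of $N$ meets both faces. Then $N$ is equivalent to a fully connected block for which the maps from $\pi_B$, $\pi_\pm$ and $\pi_N$ to $\pi$ are isomorphisms.
\end{proposition}

\subsection{Proof of the theorems, assuming the proposition}\label{ss:assuming}

We use two classical results about a compact cobordism $N$ of dimension $n\geqslant 6$ between $N^-$ and $N^+$, with a product side. The first is the $s$-cobordism theorem \cite{Ke,Mi}: if $N$ is an $h$-cobordism with zero torsion, then the product structure of the side extends to $N$. The second is Smale's theorem on minimal handle decompositions \cite{Sm,Sh}. It says that if $N$ and $N^\pm$ are simply connected, then $N$ is obtained from a collar of $N^-$ by attaching $b_k+t_k+t_{k-1}$ handles of index $k$ for each $k$. Here $b_k$ and $t_k$ refer to $H_k(N,N^-;\Z)$, and the handles are attached away from the side.

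\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both conditions hold for the empty block. They are therefore necessary, by Proposition~\ref{prop:moves}, Corollary~\ref{cor:simple} and Proposition~\ref{prop:invariant}.

Suppose that they hold. A bounded acyclic complex of free modules is contractible, so $H_*(N,N^-;\Z/2)=0$. A component of $N$ which misses $N^-$ would contribute to this homology in degree $0$, and one which misses $N^+$ would contribute in degree $n$. So Proposition~\ref{prop:simplify} applies. For the resulting block, the complex $C_*(N,N^-;\Z\pi)$ is the relative chain complex of the universal cover of $N$. By Corollary~\ref{cor:simple} it is still acyclic with zero torsion. Hence $N^-\subset N$ is a simple homotopy equivalence, and by duality $N^+\subset N$ is a homotopy equivalence. The $s$-cobordism theorem gives $N\cong N^+\times I$, which is a product enlargement of the empty block.
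\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
As $M$ is orientable, the hypothesis on $CH_0$ and $CH_n$ in (a) says that each component of $N$ meets both faces. By Proposition~\ref{prop:simplify} we may assume that $N$ and $N^\pm$ are simply connected. Smale's theorem gives a Morse function on $N$ with the stated numbers of critical points. Its negative gradient, for a metric which is a product near the side, has $N$ as a block. This proves (a).

Under the conditions of (b) this function has a single critical point, which is then the whole invariant set. Conversely, a hyperbolic rest point of index $k$ has the stated homological index. It satisfies \eqref{eq:cond} by Proposition~\ref{prop:revisited} below, applied to the block $D^k\times D^{n-k}$.
\end{proof}

\subsection{An auxiliary construction}\label{ss:aux}

Let $n\geqslant6$, and let $N_0$ be a fully connected block. We form a sequence of blocks $N_0,N_1,N_2,\dots$, each obtained from the previous one by one of the moves (M1)--(M4). The input of a move is an element, or a pair of elements, of the groups in \eqref{eq:diagram}. At each stage there are countably many admissible inputs, and the image of an admissible input at a later stage is again admissible. By a diagonal enumeration we arrange that every input which is admissible at some stage is used at a later stage.

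Let $\Pi_B$, $\Pi_\pm$, $\Pi_N$ and $\Pi_C$ be the direct limits of the five groups.

\begin{lemma}\label{lem:limit}
The maps $\Pi_B\to\Pi_\pm\to\Pi_N$ are injective, and $\Pi_B\to\Pi_C$ is an isomorphism. The group $G=\Pi_N$ is triangular, with
\[H=\Pi_B,\qquad U^\pm=\ker(\Pi_\pm\to\Pi_C),\qquad G^\pm=\Pi_\pm.\]
\end{lemma}

\begin{proof}
Every element of a direct limit, and every relation between finitely many elements, comes from a finite stage. So the map $\Pi_B\to\Pi_C$ is surjective by (M1) and injective by (M3). It factors through $\Pi_\pm$. Hence $\Pi_B\to\Pi_\pm$ is injective and $\Pi_\pm=U^\pm\rtimes H$.

By (M2), any pair $a_\pm\in\Pi_\pm$ with the same image in $\Pi_N$ comes from an element of $\Pi_B$. Suppose that $a_-$ is trivial in $\Pi_N$. Then the pair $(a_-,1)$ comes from some $b\in\Pi_B$. This $b$ is trivial in $\Pi_+$, so $b=1$ and $a_-=1$. Thus $\Pi_-\to\Pi_N$ is injective, and likewise $\Pi_+\to\Pi_N$. The same property of pairs now gives $\Pi_-\cap\Pi_+=H$.

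By (M4), every $g\in\Pi_N$ has the form $x_-^{-1}x_+$ with $x_\pm\in\Pi_\pm$. Hence $G=U^-HU^+$. Suppose that $u_-hu_+=v_-h'v_+$, with $u_\pm,v_\pm\in U^\pm$ and $h,h'\in H$. Then
\[v_-^{-1}u_-h=h'v_+u_+^{-1}\in\Pi_-\cap\Pi_+=H.\]
It follows that $u_\pm=v_\pm$ and $h=h'$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:simplify}}\label{ss:proofprop}

\underline{Step 1.} We make the block fully connected. If $N$ is empty, we first replace it by a small product $D^{n-1}\times I$. For each pair consisting of a component of $N^-$ and a component of $N^+$ in the same component of $N$, we make a left move of index $1$ along an arc joining them. Afterwards every component of either face meets $B$, and every component of $N$ has connected boundary. As $M$ is connected, the latter property implies that $C$ is connected. So we can join all the components of $B$ by right moves of index $1$. The resulting block $N_0$ is fully connected.

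\smallskip
\underline{Step 2.} We make the maps from $\pi_B$ to $\pi_\pm$ and $\pi_N$ surjective. Apply the construction of Section~\ref{ss:aux} to $N_0$. By Lemmas~\ref{lem:limit} and~\ref{lem:monodromy}, the maps from the groups of $N_0$ to their limits define a $G$-structure on $N_0$. By \eqref{eq:cond} it is induced. So the images of $\pi_\pm(N_0)$ and $\pi_N(N_0)$ in the limit lie in $\Pi_B$. These three groups are finitely generated. Hence there is a $j$ such that their images in $\pi_\pm(N_j)$ and $\pi_N(N_j)$ lie in the respective images of $\pi_B(N_j)$.

We stop the sequence at $N_j$. Suppose that (M4) has been used $r$ times up to this point. Let $g_1,\dots,g_r$ be its inputs, in order, and let $x_{i,\pm}$ be the generators that it has added. The generators added by (M1) come from $\pi_B$. It follows that
\begin{itemize}
\item $\pi_\pm$ is generated by the image of $\pi_B$ and $x_{1,\pm},\dots,x_{r,\pm}$;
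\item $\pi_N$ is generated by the image of $\pi_B$ and $x_{1,-},\dots,x_{r,-}$;
\item in $\pi_N$ we have $x_{i,+}=x_{i,-}g_i$, and $g_i$ lies in the subgroup generated by the image of $\pi_B$ and $x_{1,-},\dots,x_{i-1,-}$.
\end{itemize}
We now bring the generators into the image of $\pi_B$ one pair at a time, using only (M2). This move changes neither $\pi_\pm$ nor $\pi_N$. Suppose that the pairs with numbers smaller than $i$ have been dealt with. Then $g_i$ is the image of some $b\in\pi_B$. The elements $x_{i,-}b\in\pi_-$ and $x_{i,+}\in\pi_+$ have the same image in $\pi_N$, so we can apply (M2) to them. After that, both $x_{i,-}$ and $x_{i,+}$ lie in the images of $\pi_B$. After $r$ such moves the three maps are surjective. They remain so under (M1), (M2) and (M3), which are the only moves used below.

\smallskip
\underline{Step 3.} We make $\pi_C\to\pi$ an isomorphism. The group $\pi_B$ is finitely generated and $\pi_N$ is finitely presented. Hence the kernel of $\pi_B\to\pi_N$ is normally generated by finitely many elements $b_1,\dots,b_s$. The group $\pi_1(\p N)$ is generated by the images of $\pi_\pm$, so it is a quotient of $\pi_B$. Therefore $\pi_1(\p N)\to\pi_N$ is surjective, and its kernel is normally generated by the $b_i$. Van Kampen's theorem for $M=N\cup C$ gives
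\[\pi=\pi_C/\langle\!\langle b_1,\dots,b_s\rangle\!\rangle .\]
Apply (M2) to the pairs $(a_-,a_+)=(b_i,1)$ for $i=1,\dots,s$. This imposes exactly these relations on $\pi_C$.

\smallskip
\underline{Step 4.} Now $\pi_C=\pi$ is finitely presented. Finitely many moves (M1) make $\pi_B\to\pi_C$ surjective. Its kernel is then normally generated by finitely many elements, which we kill by (M3). So $\pi_B\to\pi$ is an isomorphism. It factors through the surjections from $\pi_B$ to $\pi_\pm$ and $\pi_N$, and hence these are isomorphisms too. \qed

\subsection{The condition on structures revisited}\label{ss:revisited}

In many situations \eqref{eq:cond} can be read off from the classical indices.

\begin{proposition}\label{prop:revisited}
Let $M$ be simply connected. Suppose that $N^-\subset N$ is bijective on components and surjective on the fundamental group of each component. If $N/N^+$ is simply connected, then $N$ satisfies \eqref{eq:cond}.
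\end{proposition}

\begin{proof}
Take a $G$-structure. The reduction $E^-$ is a section over $N^-$ of the covering $E/G^-\to N$. By the hypothesis it extends over $N$, and we denote the extension by $E^-$ as well. Over $N^+$, the bundle $E^-\cap E^+$ is isomorphic both to $E^-/U^-$ and to $E^+/U^+\cong F$. So $E^-/U^-$ and $F$ are identified over the whole of $\p N$, and they glue to an $H$-bundle over $M$. As $M$ is simply connected, this bundle has a section.

The preimage of the section in $E^-$ is a principal $U^-$-bundle over $N$. Its intersection with $E^+$ trivializes it over $N^+$, so it descends to $N/N^+$. This space is simply connected, and hence the trivialization extends over $N$. We obtain a section of $E$ which lies in $E^\pm$ over $N^\pm$ and matches the section of $F$. So the structure is induced from the trivial bundle.
\end{proof}

\begin{corollary}\label{cor:classical}
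Let $n\geqslant6$. Let $S\subset\R^n$ be an isolated invariant set of a gradient flow whose rest points are hyperbolic and have index at least $2$. Then $S$ continues to the empty set if and only if $h(S)$ and $h^*(S)$ are contractible. The same holds if all the rest points have index at most $n-2$.
\end{corollary}

\begin{proof}
Necessity is the continuation theorem. Order the rest points by the values of the potential. They give a filtration of $N$ in which, up to homotopy, cells of dimension at least $2$ are attached to $N^-$. Now apply Proposition~\ref{prop:revisited} and Theorem~\ref{thm:main}. The last statement follows by reversing time.
\end{proof}

\section{Stabilization}\label{S:stable}

Let $S\subset\R^n$ be an isolated invariant set of $X$. For $m\geqslant n$, let $S_m$ be the invariant set $S\times\{0\}$ of the field $(X(x),-z)$ on $\R^n\times\R^{m-n}$. If $N$ is a block for $S$, then $N\times D^{m-n}$ is a block for $S_m$, with exit face $N^-\times D^{m-n}$; we round the corner between the two entrance faces. So $S_m$ and $S$ have the same index, and also the same simple homotopy type of the index.

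\begin{theorem}\label{thm:stable}
Let $S,S'\subset\R^n$ be isolated invariant sets and let $m\geqslant2n+5$. Then $S_m$ continues to $S'_m$ if and only if $h(S)$ and $h(S')$ have the same pointed simple homotopy type. Moreover, every pointed simple homotopy type of finite complexes is the index of an isolated invariant set in some Euclidean space.
\end{theorem}

In the proof, an \emph{$n$-handlebody} means a compact manifold built from handles of index at most $n$. We need the uniqueness of stable thickenings, due to Mazur and Wall \cite{Ma,Wa}.

\begin{lemma}\label{lem:thick}
Let $V,V'\subset\R^m$ be $n$-handlebodies of codimension zero, where $m\geqslant2n+5$. Every simple homotopy equivalence $V\to V'$ is homotopic to a diffeomorphism obtained from an ambient isotopy of $\R^m$.
\end{lemma}

\begin{proof}
By general position for the cores of the handles, an ambient isotopy moves $V$ into $\Int V'$ so that the inclusion lies in the given homotopy class. The cores have codimension at least three, so the region between $\p V$ and $\p V'$ is an $s$-cobordism. It is therefore a product.
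\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Necessity follows from Corollary~\ref{cor:simple}. For sufficiency we put the block of $S_m$ into a normal form.

Triangulate $N^-$. The cone on $N^-$ is obtained from $N^-$ by adding an apex and then cells of dimension at most $n$. We imitate these cells by right moves, starting from the block $V=N\times D^{m-n}$. For the apex we add a disjoint product $D^{m-1}\times I$. Throughout the process, $V$ and its exit face $V^-$ are $n$-handlebodies, of dimensions $m$ and $m-1$. By general position, the attaching map $S^{k-1}\to V^-$ of the next cell is homotopic to an embedding into $\p V^-$. The complement of $V$ in $\R^m$ is $n$-connected, so this sphere bounds an embedded disk there. The right move of index $k$ along this disk attaches the required cell to $V^-$, and the same cell to $V$.

At the end, $V^-$ is contractible. Its boundary is simply connected, because the cores of its handles have codimension at least three. As $m-1\geqslant 6$, it is a disk by the $h$-cobordism theorem. The manifold $V$ has the simple homotopy type of the union of $N$ with the cone on $N^-$, that is, of $h(S)$. The base point corresponds to $V^-$.

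Do the same for $S'$, obtaining $V'$. By Lemma~\ref{lem:thick}, an ambient isotopy carries $V$ to $V'$ and matches the components containing the base points. Each component of $V'$ has connected boundary. So the two exit disks are isotopic in $\p V'$, and the two blocks are equivalent.

Finally, let $K$ be a finite pointed complex. Take a smooth regular neighbourhood of $K$ in a Euclidean space of high dimension. As its exit face, take a disk in the boundary of the component containing the base point. This block has index $K$.
\end{proof}

\begin{corollary}
Two isolated invariant sets in Euclidean spaces have stably homotopy equivalent indices if and only if they are related by continuation after multiplication by suitable hyperbolic linear flows. Here shifts in degree are allowed.
\end{corollary}

\begin{proof}
Each expanding direction suspends the index. After enough suspensions the indices are homotopy equivalent and simply connected, so the equivalence is simple. Now add contracting directions and apply Theorem~\ref{thm:stable}. The converse is the continuation theorem.
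\end{proof}

\begin{remark}
With contracting directions alone, the word `simple' cannot be dropped. The lens spaces $L(7,1)$ and $L(7,2)$ are homotopy equivalent but not simple homotopy equivalent \cite{Mi}. Realized as attractors, they have the same index, but they are not related by continuation in any dimension.
\end{remark}

\section{Non-continuation results}\label{S:non}

We now show that \eqref{eq:cond} does not follow from the triviality of the two indices. In view of Corollary~\ref{cor:classical}, an example in high dimensions needs rest points of both very low and very high index.

\begin{theorem}\label{thm:example}
For every $n\geqslant3$ there is a gradient flow on $\R^n$ with an isolated invariant set $T$ such that
\begin{itemize}
\item $T$ contains four rest points, which are hyperbolic of indices $1$, $2$, $n-2$ and $n-1$;
\item $h(T)$ and $h^*(T)$ are contractible;
\item $T$ does not continue to the empty set.
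\end{itemize}
\end{theorem}

Let $V$ be the orientable $n$-manifold made of one $0$-handle and two $1$-handles. Its fundamental group is the free group $\Phi=\langle a,x\rangle$.

\begin{lemma}\label{lem:sub}
Let $w\in\Phi$ have exponent sum $1$ in $x$. There is a copy $V_0\subset\Int V$ of $V$ whose two free generators map to $a$ and $w$, with the following property. The manifold $W=V\setminus\Int V_0$ is obtained from a collar of $\p V_0$ by attaching a $1$-handle and a $2$-handle with incidence number $\pm1$.
\end{lemma}

\begin{proof}
Start with $V_0$, and call its generators $a$ and $c$. Attach a further orientable $1$-handle, with generator $x$. Consider the automorphism of $\langle a,c,x\rangle$ which fixes $a$ and $x$ and sends $c$ to $cw^{-1}$. It is induced by a diffeomorphism of the new handlebody, obtained by sliding one foot of the handle $c$. Take the framed circle along which a $2$-handle would cancel the handle $c$, and attach a $2$-handle along its image under this diffeomorphism. The result is diffeomorphic to $V$. Its fundamental group is freely generated by $a$ and $x$, and $c=w$ in it. The incidence number of the $2$-handle with the handle $x$ is the exponent sum of $x$ in $cw^{-1}$, which is $-1$.
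\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $G=A_5$ be the triangular group of Example~\ref{ex:A5}. Define $\varphi\colon\Phi\to G$ by
\[\varphi(a)=(1\,2\,3)\in G^-,\qquad\varphi(x)=(1\,2\,3\,4\,5)\in G^+.\]
This map is surjective and $G$ is simple. So the normal closure of $a$ maps onto $G$, and so does the normal closure of $x$. Hence there are elements $w,w'\in\ker\varphi$ with
\[w\equiv x \pmod{\langle\!\langle a\rangle\!\rangle},\qquad w'\equiv a\pmod{\langle\!\langle x\rangle\!\rangle}.\]
Lemma~\ref{lem:sub} gives $V_0\subset V$ with generators $a,w$ and complement $W$. With the roles of $a$ and $x$ exchanged, it gives $V_0'\subset V$ with generators $x,w'$ and complement $W'$. Inside the double $DV=V\cup_{\p V}V$ we put
\[N=W\cup_{\p V}W',\qquad N^-=\p V_0,\qquad N^+=\p V_0'.\]
This is a block with empty corner. It is built from $N^-$ by two handles of indices $1$ and $2$ in $W$, followed by two handles of indices $n-2$ and $n-1$ in $W'$. Let $T$ be the invariant set of the negative gradient of a corresponding Morse function.

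\emph{The indices.} Up to homotopy, $W/N^-$ is a circle with a $2$-cell attached by a map of degree $\pm1$. Similarly, $N/W=W'/\p V$ is an $(n-2)$-sphere with an $(n-1)$-cell attached by a map of degree $\pm1$. Both spaces are contractible, and hence so is $N/N^-$. By symmetry, $N/N^+$ is contractible.

\emph{The obstruction.} The folding map $DV\to V$ and $\varphi$ define a principal $G$-bundle $E$ over $N$. Up to conjugation, its monodromy group over $N^-$ is generated by $\varphi(a)$ and $\varphi(w)=1$, so it lies in $G^-$. Its monodromy group over $N^+$ is generated by $\varphi(x)$ and $\varphi(w')=1$, so it lies in $G^+$. Hence the reductions $E^\pm$ exist, and since $H=1$ they complete $E$ to a $G$-structure. The bundle $E$ is not trivial, so this structure is not induced. As $H=1$, this conclusion does not depend on the ambient manifold. By Propositions~\ref{prop:moves} and~\ref{prop:invariant}, $T$ does not continue to the empty set in any manifold which contains a neighbourhood of it.

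\emph{The embedding for $n\geqslant4$.} We have $DV=(S^1\times S^{n-1})\#(S^1\times S^{n-1})$. Represent $a$ and $w$ by disjoint circles in $\Int V_0$. In these dimensions homotopic circles are isotopic. So a suitably framed surgery on the first circle gives $S^1\times S^{n-1}$, in which the second circle represents the generator $x$. A suitably framed surgery on the second circle then gives $S^n$. Both surgeries take place in $\Int V_0$. Therefore $N$ embeds in $S^n$ as a proper subset, and hence in $\R^n$.

\emph{The embedding for $n=3$.} Choose the gradient to be Morse--Smale and standard near the rest points. All the rest points have index $1$ or $2$, so $T$ consists of them and of finitely many connecting orbits. Thus $T$ is a finite graph in an orientable $3$-manifold, and a regular neighbourhood of it embeds in $\R^3$.

In both cases we extend the function and the metric from a compact neighbourhood of $T$ to the whole of $\R^n$.
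\end{proof}

\begin{corollary}
Let $n\geqslant3$, and let $S\neq M$ be any isolated invariant set in $M$. Then infinitely many continuation classes in $M$ have forward index $h(S)$ and backward index $h^*(S)$.
\end{corollary}

\begin{proof}
For a block $N$, let $\nu(N)$ be the number of isomorphism classes of $G$-structures on it, where $G$ is the group of Example~\ref{ex:A5}. This number is finite and positive. It is invariant under continuation and multiplicative under disjoint union. Choose a block $N\neq M$ for $S$, and add to it $k$ disjoint copies of a block $N_T$ for $T$, placed in balls in $M\setminus N$. Each index is changed by a wedge sum with contractible spaces, so its homotopy type stays the same. The new block has $\nu(N)\,\nu(N_T)^k$ structures, and $\nu(N_T)\geqslant2$.
\end{proof}

\begin{remark}
The bound $n\geqslant3$ in Theorem~\ref{thm:example} is sharp. Let $N$ be a connected block in a surface, with $H_*(N,N^-;\Z/2)=0$. Then $N^-$ is an arc and $N$ is a disk, or $N^-$ is a circle and $N$ is an annulus. In either case $N$ is a product, and the invariant set continues to the empty set.
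\end{remark}

\end{document}
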